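\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\db}{\bar\partial}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\spn}[1]{\langle#1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Abelian Sandpile near its Source}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the scaling limit of the single-source Abelian sandpile on $\Z^2$ is piecewise constant in a neighbourhood of the origin, outside a closed set of Hausdorff dimension at most $1.9$. This confirms an observation of Levine, Pegden and Smart. The pieces correspond to circles of the Apollonian band packing and are placed according to the map $x\mapsto 1/(\pi x^2)$. As an application, we show that near its source the sandpile itself is a patchwork of periodic patterns, in which the pattern of every circle of the packing occurs.
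\end{abstract}
\begin{center}
{\small\textbf{Keywords:} growth model, Abelian sandpile, odometer, scaling limit, Apollonian circle packing.}
\end{center}

\section{Introduction}

The Abelian sandpile was introduced by \textsc{Bak, Tang and Wiesenfeld} \cite{BTW}. A vertex of $\Z^2$ holding at least four chips may \emph{topple}, that is, pass one chip to each neighbour. Start with $n$ chips at the origin and topple as long as possible. Neither the final configuration $s_n$ nor the \emph{odometer function} $u_n$, which counts the topplings at each vertex, depends on the order of the topplings.

Pictures of $s_n$ show a fractal arrangement of patches, each filled with a periodic pattern. \textsc{Ostojic} \cite{Ost} explained heuristically that the odometer should be quadratic on each patch, and that the arrangement is governed by the map $x\mapsto 1/x^2$. Taking the patches and their adjacencies from simulations, \textsc{Dhar, Sadhu and Chandra} \cite{DSC} computed the corresponding picture for a directed lattice from a system of linear equations.

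The rigorous theory starts from the least action principle of \textsc{Fey, Levine and Peres} \cite{FLP}. \textsc{Pegden and Smart} \cite{PS13} used it to show that $s_n([\sqrt n x])$ converges weakly-$*$ to a function $s$, and that $n^{-1}u_n([\sqrt n x])$ converges to a solution $u$ of a degenerate elliptic equation. Here $[\,\cdot\,]$ denotes a nearest lattice point. \textsc{Levine, Pegden and Smart} identified the equation \cite{LPS17} and constructed piecewise quadratic solutions of it \cite{LPS16}. \textsc{Pegden and Smart} \cite{PS20} proved that periodic patterns appear wherever the limit is one of the quadratics in question. For recent progress on the outer boundary of the pile see \textsc{Kalinin} \cite{Kal}.

These results do not say that $u$ itself is piecewise quadratic. It is noted in \cite[Section 1.4]{LPS17} that $s$ appears to be locally constant near the origin. The closest result we know of is in \cite[Section 1.3]{LPS16}: \emph{if} $u$ is quadratic on three suitably touching regions, then it is piecewise quadratic between them. Removing this hypothesis is described there as a considerable challenge. In the present paper we remove it in a neighbourhood of the origin.

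We identify $\R^2$ with $\C$. For $k\in\Z$, take the Apollonian packing generated by the lines $\Re\zeta=2k$ and $\Re\zeta=2k+2$ and the unit circle with centre $2k+1$. The \emph{band packing} $\B$ consists of all proper circles of these packings. It is invariant under conjugation and under translation by $2\Z[i]$. To a circle $C\in\B$ with centre $c$ and radius $r$ we attach the matrix
\begin{equation*}
M_C=\frac12\begin{pmatrix}2+r+\Re c&-\Im c\\-\Im c&2+r-\Re c\end{pmatrix}.
\end{equation*}

The paper is organized as follows. Section \ref{sec:prelim} collects the known results that we use. In Section \ref{sec:hodo} we turn the equation for $u$ into a linear problem, which is solved in Section \ref{sec:linear}. In Section \ref{sec:patches} we deduce our main result.

\begin{thm}\label{thm:main}
There exist $r_1\in(0,\frac12)$, $K<\infty$ and a compact set $E\ni0$ of Hausdorff dimension at most $1.9$ with the following property. For every connected component $P$ of $\{\abs x<r_1\}\setminus E$ there is a circle $C\in\B$, with centre $c$ and radius $r$, such that on $P$
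\begin{equation*}
D^2u=M_C,\qquad s=2+r,\qquad \Big\lvert c-\frac1{\pi x^2}\Big\rvert\le K\log\frac1{\abs x}.
\end{equation*}
\end{thm}

We call these components \emph{patches}. The plan of the proof has a parallel in the work of \textsc{Huss and Sava} \cite{HS} on rotor-router aggregation on the comb. They determine an odometer by solving for it explicitly on each tooth and gluing the teeth along the backbone. In their computation of the harmonic measure, the gluing conditions form a linear recurrence. In our problem the pieces are not visible in advance, but they become so when the Hessian of $u$ is taken as the independent variable. The discs of $\B$ then play the role of the teeth, and the set between them that of the backbone. The gluing conditions form a linear recurrence on a tree, and we find all its bounded solutions.

The recurrence also tells us which circles occur.

\begin{thm}\label{thm:all}
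For every $C\in\B$, every neighbourhood of the origin contains a patch whose circle is a translate of $C$ by an element of $2\Z[i]$.
\end{thm}

In particular, the values taken by $s$ on the patches in any neighbourhood of the origin are exactly the numbers $2+1/\kappa$, where $\kappa=1,4,9,12,\dots$ runs through the curvatures of $\B$.

As an application we return to the lattice. Let $p_C$ be the periodic sandpile attached to $C$ in \cite{LPS17}, see Theorem \ref{thm:stab} below.

\begin{thm}\label{thm:pattern}
Fix $N\geq1$. Call $y\in\Z^2$ \emph{good} if $y/\sqrt n$ lies in a patch, with circle $C$ say, and $s_n$ agrees with a translate of $p_C$ at all vertices within distance $N$ of $y$. Then the proportion of good vertices in $\{\abs y<r_1\sqrt n\}$ tends to $1$ as $n\to\infty$.
\end{thm}

We point out that we do not compute $r_1$, and that we make no claim about the outer part of the pile.

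\section{Preliminaries}\label{sec:prelim}

Throughout, $K$ denotes a finite constant which may change from line to line, and $\partial,\db$ are the Wirtinger derivatives.

\subsection{The Sandpile Equation}

Let $\Gamma$ be the closure of the set of symmetric $2\times2$ matrices $M$ for which some $g:\Z^2\to\Z$ satisfies $g(y)\ge\frac12y\cdot My$ and $\Delta g\le3$. Here $\Delta g(y)=\sum_{y'\sim y}(g(y')-g(y))$. Put $\Phi(x)=-\frac1{2\pi}\log\abs x$.

\begin{thm}[Pegden, Smart \cite{PS13}; see also {\cite[Section 1.1]{LPS16}}]\label{thm:PS}
The functions $n^{-1}u_n([\sqrt nx])$ converge to $u$ locally uniformly on $\C\setminus\{0\}$. The function $u-\Phi$ is continuous on $\C$, its distributional Laplacian is $s\in L^\infty$, and $D^2u\in\partial\Gamma$ in the viscosity sense on $\{u>0\}\setminus\{0\}$.
\end{thm}

Two viscosity solutions on a bounded open set, which are continuous up to the boundary and agree there, are equal \cite[Section 2.3]{LPS16}.

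\begin{thm}[Levine, Pegden, Smart \cite{LPS17}]\label{thm:LPS}
A matrix $M$ belongs to $\Gamma$ if and only if its trace is at most $2$ or $M_C-M$ is positive semidefinite for some $C\in\B$.
\end{thm}

An integer function $g$ is \emph{recurrent} on a set if $\Delta g\le3$ there, and $g-g'$ obeys the maximum principle on every finite subset on which the integer function $g'$ satisfies $\Delta g'\le 3$. We need the following qualitative form of the pattern stability theorem.

\begin{thm}[\cite{LPS17}, {\cite[Section 3]{PS20}}]\label{thm:stab}
For each $C\in\B$ there is $o_C:\Z^2\to\Z$ with $o_C(y)=\frac12y\cdot M_Cy+O(1+\abs y)$ such that $p_C=\Delta o_C$ is periodic and the following holds. Fix $N$. Let $g_n$ be recurrent on a disc of radius $R_n\to\infty$, with $\abs{g_n-o_C}=o(R_n^2)$ uniformly on this disc. Then, for a proportion tending to $1$ of its vertices $y$, the function $\Delta g_n$ agrees with a translate of $p_C$ within distance $N$ of $y$.
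\end{thm}

The \emph{gasket} $\A$ is the complement of the open discs of $\B$. Let $H(\zeta)=\operatorname{dist}(\zeta,\A)$. Thus $H$ is $1$-Lipschitz, $0\le H\le1$, and $H(\zeta)=r-\abs{\zeta-c}$ in the disc with centre $c$ and radius $r$. By Theorem \ref{thm:LPS}, the condition $D^2u\in\partial\Gamma$ reads $\Delta u=2+H(4\partial^2u)$.

Fix an open disc $D$ about $0$ on whose closure $u>0$, and set
\begin{equation*}
f=4\partial\big(u-\tfrac12\abs x^2\big).
\end{equation*}
Since $s$ is bounded, $u-\Phi\in W^{2,p}_{\mathrm{loc}}$ for all $p<\infty$. Hence $u$ is twice differentiable almost everywhere, and at such points of $D$ the equation holds classically. We obtain
\begin{equation}\label{eq:belt}
s-2=\db f=H(\partial f)\quad\text{a.e.\ in }D,\qquad f+\frac1{\pi x}\in W^{1,p}(D).
\end{equation}

\subsection{Gaps of the Packing}

Removing the open unit discs of $\B$ from the plane leaves closed curvilinear quadrilaterals, each symmetric about a line $\Re\zeta\in2\Z$. These are the \emph{gaps} of depth $0$. The gaps of depth $\ell+1$ are the \emph{children} of those of depth $\ell$, defined as follows. From a quadrilateral we remove the two discs inscribed in its halves, which leaves two quadrilaterals along the line and one triangle on either side. From a triangle we remove the inscribed disc, which leaves three triangles. Each child shares a corner with its parent. The corners of gaps will be called \emph{contacts}; each lies on exactly two circles of $\B$.

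We use some standard facts about Apollonian packings. Every disc of $\B$ is eventually removed. Gaps of equal depth meet only in corners, and their diameters tend to $0$ with the depth. The gasket has measure zero, and its points which lie on no circle are dense in it. Finally, by the theorem of Descartes, if the curvatures of the sides of a triangle have sum $S$, then the curvature $\kappa_0$ of the inscribed circle satisfies
\begin{equation}\label{eq:desc}
S\le\kappa_0\le(1+2/\sqrt3)\,S.
\end{equation}

\subsection{Elliptic Maps}

Call a smooth map $\phi$ on a plane domain \emph{elliptic} if $\db\phi=\mu\,\partial\phi+\nu\,\overline{\partial\phi}$ with smooth coefficients satisfying $\sup(\abs\mu+\abs\nu)<1$. The following is classical, see \cite{AIM,ACFJK}.

\begin{lem}\label{lem:deg}
A non-constant elliptic map is open and discrete, and has positive local degree at every point. The local degree is $1$ where $D\phi\ne0$, and at least $2$ where $D\phi=0$.
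\end{lem}

Indeed, such a map is quasiregular. Its first non-constant Taylor term at a point solves the system with frozen coefficients, so it is a power of $x$ up to real linear changes of the variables. We use the lemma together with the argument principle: the winding number of $\phi$ along a circle is the sum of the local degrees of its zeros inside.

\section{The Hessian as a Coordinate}\label{sec:hodo}

For a uniformly elliptic equation of the form \eqref{eq:belt}, it is known that $\partial f$ is quasiregular \cite{ACFJK}, and taking it as a new variable is the classical hodograph method. Our equation is degenerate almost everywhere, so we first approximate it. Let $H_j$ be $1-1/j$ times a mollification of $H$ at scale $1/j$. Then
\begin{equation*}
0\le H_j\le1,\qquad \sup\abs{\partial H_j}<\tfrac12,\qquad \varepsilon_j:=\sup\abs{H_j-H}\to0,
\end{equation*}
and $dH_j\to dH$ in $L^1_{\mathrm{loc}}$.

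\begin{lem}\label{lem:approx}
There are smooth solutions $f_j$ of $\db f_j=H_j(\partial f_j)$ on $D\setminus\{0\}$ with $f_j-f\to0$ uniformly. On a fixed disc about $0$, the functions $f_j+1/(\pi x)$ have modulus of continuity $Kt\log(1/t)$, with $K$ independent of $j$.
\end{lem}

\begin{proof}
Let $\mathcal T$ be the Cauchy transform, so that $\db\mathcal T\mu=\mu$ and $\mathcal S=\partial\mathcal T$ is an isometry of $L^2(\C)$. Put $\mu=1_DH(\partial f)$ and $F=f-\mathcal T\mu$. By \eqref{eq:belt}, $F+1/(\pi x)$ is holomorphic in $D$. The equation $\mu_j=1_DH_j(F'+\mathcal S\mu_j)$ has a solution by the contraction principle in $L^2$. Then $f_j=F+\mathcal T\mu_j$ solves the required equation almost everywhere. The modulus of continuity is that of the Cauchy transform of a bounded function.

The difference quotients of $f_j$ are quasiregular with a common distortion bound, and they are locally bounded in $L^2$. Hence they are locally uniformly H\"older continuous, and $f_j\in C^{1,\alpha}_{\mathrm{loc}}$. Let $\delta_j=\mu_j-\mu$ and $\psi_j=-\Phi*\delta_j$. The function $\psi_j$ is real, and $f_j-f=\mathcal T\delta_j=4\partial\psi_j$. So $g=u-\frac12\abs x^2+\psi_j$ is a $C^{2,\alpha}$ solution of the smooth uniformly elliptic equation $\Delta g=H_j(4\partial^2g)$. By Schauder theory it is smooth.

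It remains to prove convergence. We have $\abs{\delta_j}\le1_D$ and $\abs{\delta_j}\le\abs{\mathcal S\delta_j}+\varepsilon_j$. Thus the Jacobian $\mathcal J_j=\abs{\mathcal S\delta_j}^2-\delta_j^2$ of $\mathcal T\delta_j$ is at least $-2\varepsilon_j1_D$. Its integral over $\C$ vanishes, so $\int\abs{\mathcal J_j}\to0$. The sequence $\psi_j$ is precompact in $C^1_{\mathrm{loc}}$; let $\psi$ be a limit point. Outside $\overline D$ we have $\mathcal J_j=\abs{(\mathcal T\delta_j)'}^2$ and $\abs{\mathcal T\delta_j}\le K/\abs x$, so $\psi$ is constant there.

If $\psi$ were not constant in $D$, then $\psi_j(x)-p\cdot x$ would have an interior extremum in $D$ for all small $p$ and all large $j$. The image of $D$ under $\mathcal T\delta_j$ would then contain a fixed disc. But by the area formula for $W^{1,4}$ maps, this image has area at most $\int\abs{\mathcal J_j}$. Hence $\psi$ is constant, and $f_j-f\to0$.
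\end{proof}

\begin{lem}\label{lem:hess}
There are $r_0>0$ and $K$ such that $\zeta_j=\partial f_j$ satisfies, for all $j$,
\begin{equation}\label{eq:hess}
\Big\lvert\zeta_j(x)-\frac1{\pi x^2}\Big\rvert\le K\log\frac1{\abs x}\quad\text{for }0<\abs x\le r_0.
\end{equation}
\end{lem}

\begin{proof}
Fix a small $x\neq0$, write $\zeta=\zeta_j(x)$, and let
\begin{equation*}
\phi(\xi)=f_j(x+\xi)-f_j(x)-\zeta\xi-H_j(\zeta)\bar\xi.
\end{equation*}
Then $\db\phi=H_j(\zeta+\partial\phi)-H_j(\zeta)$, so $\phi$ is elliptic with $\mu=\bar\nu=\int_0^1(\partial H_j)(\zeta+t\,\partial\phi)\,dt$. Moreover $\phi$ and $D\phi$ vanish at $0$. On the circle $\abs\xi=\abs x^3$, Lemma \ref{lem:approx} gives
\begin{equation*}
\Big\lvert\phi(\xi)-\Big(\frac1{\pi x^2}-\zeta\Big)\xi\Big\rvert\le K\abs\xi\log\frac1{\abs x}.
\end{equation*}
If \eqref{eq:hess} failed with this $K$, then $\phi$ would have winding number $1$ along the circle. This contradicts Lemma \ref{lem:deg}.
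\end{proof}

Differentiating the equation for $f_j$ gives $\db\zeta_j=\alpha\,\partial\zeta_j+\bar\alpha\,\overline{\db\zeta_j}$ with $\alpha=(\partial H_j)(\zeta_j)$. Solving for $\db\zeta_j$, we see that $\zeta_j$ is elliptic, with $\abs\mu+\abs\nu=\abs\alpha/(1-\abs\alpha)$. By \eqref{eq:hess}, there is a branch $\eta_j$ of $(\pi\zeta_j)^{-1/2}$ such that $\eta_j(x)/x\to1$ as $x\to0$, uniformly in $j$. We decrease $r_0$ so that $\abs{\eta_j(x)-x}\le\abs x/10$ for $\abs x\le r_0$, and put
\begin{equation*}
X=\{\eta:0<\abs\eta<r_0/2\}.
\end{equation*}
For $\eta\in X$, the winding number of $\eta_j-\eta$ is $1$ along $\abs x=r_0$ and $0$ along small circles about the origin. By Lemma \ref{lem:deg}, the point $\eta$ has exactly one preimage $z_j(\eta)$, and the map $z_j$ is smooth on $X$.

We regard $X$ as the double cover of $\{\abs\zeta>R\}$, where $R=4/(\pi r_0^2)$, with local coordinate $\zeta=1/(\pi\eta^2)$. Points of $X$ are denoted by $\zeta$, the sheet being understood. Circles, gaps and the gasket are lifted to $X$.

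The affine approximation of $f_j$ at the point $z_j(\zeta)$ is
\begin{equation*}
G_j(\zeta,x)=B_j(\zeta)+\zeta x+H_j(\zeta)\bar x,\qquad B_j=f_j(z_j)-\zeta z_j-H_j\bar z_j.
\end{equation*}
Since $d(f_j(z_j))=\zeta\,dz_j+H_j\,d\bar z_j$, we have $dB_j=-z_j\,d\zeta-\bar z_j\,dH_j$. The $z_j$ are uniformly bounded, and the $B_j$ are locally uniformly bounded and Lipschitz. Pass to a subsequence along which $z_j\to z$ weakly-$*$ and $B_j\to B$ locally uniformly. We arrive at the linear equation
\begin{equation}\label{eq:lin}
dB=-z\,d\zeta-\bar z\,dH\quad\text{a.e.\ on }X,
\end{equation}
where $z$ is bounded and, off a null set,
\begin{equation}\label{eq:asym}
z/\eta\to1\quad\text{as }\eta\to0.
\end{equation}
Put $G(\zeta,x)=B(\zeta)+\zeta x+H(\zeta)\bar x$. The next lemma will allow us to recover $f$ from $G$.

\begin{lem}\label{lem:branch}
Suppose that, along a subsequence, $\zeta^{(j)}\to\zeta^*\in X$ and $x_j=z_j(\zeta^{(j)})\to x$. Then $G(\zeta^*,x)=f(x)$. Along every small circle about $\zeta^*$ on which $G(\cdot,x)-f(x)$ does not vanish, its winding number is at least $2$.
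\end{lem}

\begin{proof}
Let $\phi_j=G_j(\cdot,x_j)-f_j(x_j)$ and $e_j=x_j-z_j$. Then $\partial\phi_j=e_j+\bar e_j\partial H_j$ and $\db\phi_j=\bar e_j\db H_j$. Eliminating $e_j$ shows that $\phi_j$ is elliptic, because $\sup\abs{\partial H_j}<\frac12$. It is not constant, and both $\phi_j$ and $D\phi_j$ vanish at $\zeta^{(j)}$. Since $x\ne0$, we have $\phi_j\to G(\cdot,x)-f(x)$ locally uniformly, and Lemma \ref{lem:deg} gives the claim.
\end{proof}

\section{The Linear Problem}\label{sec:linear}

Let $X'$ be the part of $X$ where $\abs\zeta\ge R+10$. We only consider discs which meet $X'$, the gaps of depth $0$ which meet $X'$ or these discs, and the circles inside or bounding such gaps. Each such gap lies in one chart of $X$, together with its four unit discs. For a lifted circle $C$ with centre $c$ and radius $r$, define the affine map
\begin{equation*}
A_C(x)=G(c,x)=B(c)+cx+r\bar x.
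\end{equation*}
For distinct circles of $\B$ we have $\abs{c-c'}>\abs{r-r'}$, so that
\begin{equation}\label{eq:inv}
x\mapsto(c-c')x+(r-r')\bar x\quad\text{is invertible.}
\end{equation}
This section is devoted to the following statement.

\begin{prop}\label{prop:lin}
After modification on a null set, $z$ has the following properties on $X'$.
\begin{enumerate}[\upshape(a)]
\item It is continuous away from the centres of the circles, and constant on each radius $\{c+\rho\e^{i\theta}:0<\rho\le r\}$.
\item If $\zeta$ lies on this radius and $x-z(\zeta)\in\R\e^{-i\theta/2}$, then $G(\zeta,x)=A_C(x)$.
\item The set $z(\A\cap X')$ has Hausdorff dimension at most $1.9$.
\end{enumerate}
\end{prop}

\subsection{The Solution in one Disc}

\begin{lem}\label{lem:disc}
For each circle $C$ there is a real Lipschitz function $h$, with $h(\theta+2\pi)=-h(\theta)$, such that for $\zeta=c+\rho\e^{i\theta}$ and $0<\rho\le r$,
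\begin{align}
z(\zeta)&=\big(2h'(\theta)+ih(\theta)\big)\e^{-i\theta/2}\quad\text{a.e.},\label{eq:zh}\\
G(\zeta,x)-A_C(x)&=2i\rho\,\e^{i\theta/2}\big(\Im(x\e^{i\theta/2})-h(\theta)\big).\label{eq:Gh}
\end{align}
\end{lem}

\begin{proof}
Let $V=(B(c)-B(\zeta))\e^{-i\theta/2}$. As $dH=-d\rho$, equation \eqref{eq:lin} becomes
\begin{equation*}
V_\rho=2i\Im(z\e^{i\theta/2}),\qquad V_\theta=i\rho z\e^{i\theta/2}-\tfrac i2V.
\end{equation*}
Since $V=0$ at $\rho=0$, the first equation shows that $V=2i\rho h(\rho,\theta)$ with $h$ real. The second gives $z\e^{i\theta/2}=2h_\theta+ih$. Substituting this into the first, we get $h_\rho=0$. Both formulas follow.
\end{proof}

By \eqref{eq:Gh}, $G(\cdot,x)$ is constant along the radius with angle $\theta$ whenever $x$ lies on the line $\Im(x\e^{i\theta/2})=h(\theta)$. At a contact $t$ of circles $C$ and $C'$ the two angles differ by $\pi$, so the two lines are perpendicular. Let $Z_t$ be their intersection. Then $\abs{Z_t}\le\sqrt2\norm z_\infty$, and we obtain the \emph{gluing condition}
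\begin{equation}\label{eq:glue}
A_C(Z_t)=G(t,Z_t)=A_{C'}(Z_t).
\end{equation}

\subsection{Circles as Planes}

In order to solve \eqref{eq:glue} we attach vectors to the contacts; similar vectors appear in \textsc{Stange} \cite{Sta} and in \cite{LPS17}. For $v=(v',v'')\in\C^2\setminus\{0\}$ write $[v]=v''/v'$, a point of the Riemann sphere. Let $\Omega(v,w)=v'w''-v''w'$, and let $\spn{v,w}$ denote the \emph{real} span.

Call a real plane $\Pi\subset\C^2$ \emph{admissible} if $\Omega$ is purely imaginary and not identically zero on it. Then $[\Pi]$ is a circle or a line. Planes with the same image differ by a complex factor, so $\Pi$ and $i\Pi$ are the only admissible planes over $[\Pi]$. If two admissible planes contain $v\neq0$, their images are equal or tangent at $[v]$. Indeed, the planes have the form $\spn{v,w}$ and $\spn{v,w+\lambda v}$, and the images become parallel lines when $[v]$ is sent to infinity.

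For $C\in\B$ put
\begin{equation*}
\Pi_C=\{(e,ce+r\bar e):e\in\C\}.
\end{equation*}
On the vectors with first coordinates $e_1,e_2$ the form $\Omega$ equals $2ir\Im(e_1\bar e_2)$. Thus $\Pi_C$ is admissible, and $[\Pi_C]=C$. The vectors over $c+r\e^{i\theta}$ are those with $e\in\R\e^{-i\theta/2}$. By \eqref{eq:inv}, the planes of distinct circles meet only in $0$.

Let $W_t=(Z_t,G(t,Z_t))$. By \eqref{eq:glue}, this family of vectors is \emph{compatible}: its first coordinates are bounded, and
\begin{equation*}
W_t-W_{t'}\in\Pi_C\quad\text{for all contacts }t,t'\in C.
\end{equation*}
The next two subsections use nothing else about $W$.

\subsection{Triangles}

Let $T$ be a triangular gap with sides on $C_1,C_2,C_3$; indices are taken modulo $3$. A \emph{frame} of $T$ is a triple of vectors with $y_1+y_2+y_3=0$ and $\Omega(y_1,y_2)=2$, such that $\Pi_{C_k}=\spn{y_k,iy_{k+1}}$ and the side on $C_k$ is the image of the non-negative combinations of $y_k$ and $iy_{k+1}$.

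A frame of $T$ gives frames of its children. Put $\hat y_k=y_k+iy_{k+1}$. These vectors have sum zero and $\Omega(\hat y_1,\hat y_2)=-2i$. So they span an admissible plane, whose image touches the three sides at the points $[\hat y_k]$. This image is the inscribed circle $C_0$. The plane meets $\Pi_{C_1}$ in a line, so it is $i\Pi_{C_0}$ rather than $\Pi_{C_0}$. It follows that
\begin{equation*}
(y_k,\,-i\hat y_k,\,\hat y_{k-1})
\end{equation*}
is a frame of the child $T_k$ at the corner $[y_k]$.

Write the increment of $W$ from $[y_k]$ to $[y_{k+1}]$ as $\alpha_ky_k+\beta_kiy_{k+1}$, with real coefficients. The three increments have sum zero, so $\alpha_k+i\beta_{k-1}$ does not depend on $k$. Hence there are real numbers $a=a(T)$ and $b=b(T)$ with
\begin{equation}\label{eq:side}
W_{[y_{k+1}]}-W_{[y_k]}=a\,y_k+b\,iy_{k+1},\qquad k=1,2,3.
\end{equation}
Let $d_k$ be the first coordinate of $y_k$, and $\kappa_k$ the curvature of $C_k$. From $\Omega(y_k,iy_{k+1})=2i$ and $d_1+d_2+d_3=0$ we get
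\begin{equation}\label{eq:curv}
\kappa_k=-\Re(d_k\bar d_{k+1}),\qquad\abs{d_k}^2=\kappa_{k-1}+\kappa_k.
\end{equation}
Define the \emph{size} of $T$ by $\norm T=\abs a\sqrt{\kappa_1+\kappa_2+\kappa_3}$.

\begin{lem}\label{lem:tri}
If $T$ has a frame, then $a(T)=b(T)$ and $a(T_k)=a(T)/3$. Moreover
\begin{equation}\label{eq:trisize}
\norm{T_k}\le\tfrac23\norm T,\qquad\sum_k\norm{T_k}^2\le\frac{5+2\sqrt3}9\,\norm T^2.
\end{equation}
\end{lem}

\begin{proof}
Let $a_k,b_k$ be the parameters of $T_k$. The side on $C_k$ consists of a side of $T_k$ and a side of $T_{k+1}$. Therefore
\begin{equation*}
ay_k+b\,iy_{k+1}=a_ky_k+(b_k+a_{k+1})\hat y_k+b_{k+1}\,iy_{k+1},
\end{equation*}
that is,
\begin{equation}\label{eq:trirec}
a=a_k+b_k+a_{k+1},\qquad b=b_k+a_{k+1}+b_{k+1}.
\end{equation}
Subtracting and summing over $k$, we see that $a-b$ is the average of the numbers $a_k-b_k$. By iteration, it is the average of this difference over all descendants of any given depth.

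Let $e=ad_k+b\,id_{k+1}$ be the increment of $Z$ along the side of largest curvature. By \eqref{eq:curv}, $\Re(e\bar d_{k+1})=-a\kappa_k$ and $\Re(e\,\overline{id_k})=-b\kappa_k$. Hence $\abs a,\abs b\le\abs e\sqrt{2/\kappa_k}$. The same bound holds for every descendant. Now $Z$ is bounded, and by \eqref{eq:desc} the sum of the curvatures grows by at least $2$ in each generation. So the parameters tend to $0$ uniformly with the depth, and $a=b$.

The same is true of the children, and \eqref{eq:trirec} then gives $a_k=a/3$. If $S$ is the curvature sum of $T$, the curvature sums of the children are at most $4S$ each and add up to $2S+3\kappa_0\le(5+2\sqrt3)S$. This proves \eqref{eq:trisize}.
\end{proof}

This subdivision rule is the one behind the Apollonian triangulations of \cite{LPS16}. What matters for us is that boundedness forces it.

\subsection{Quadrilaterals}

Fix a gap of depth $0$. A translation of the $\zeta$-plane acts on $\C^2$ by a shear which preserves first coordinates, so we may assume that $0$ and $2i$ are corners of the gap. The map $J(v',v'')=(-i\bar v',i\bar v'')$ sends $\Pi_C$ to the plane of the mirror image of $C$ in the imaginary axis. Hence the \emph{mirrored family} $t\mapsto JW_{-\bar t}$ is compatible as well. Triangles to the right of the axis will always be treated as left triangles for the mirrored family.

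To every quadrilateral $Q$ in our gap we assign vectors $v,w$, with $\Omega(v,w)=2i$, such that $[v]$ and $[w]$ are its corners on the axis and its two left circles have the planes
\begin{equation*}
\Pi=\spn{v,w-iv},\qquad\Pi'=\spn{w,v+iw}.
\end{equation*}
At depth $0$ take $v=(1,0)$ and $w=(1,2i)$. Given $v$ and $w$, put $m=v+w$ and
\begin{equation*}
y_1=m-iv,\qquad y_2=-v-iw,\qquad y_3=im-w.
\end{equation*}
The plane $\Pi''=\spn{m,v+im}=\spn{m,w-im}=\spn{y_3,iy_1}$ is admissible. It shares $m$ with $\spn{v,w}$, whose image is the axis, while $i\Pi''$ shares $y_1$ with $\Pi$ and $iy_3$ with $\Pi'$. As before, $\Pi''$ is therefore the plane of the circle inscribed in the left half of $Q$. So we can assign $(v,m)$ and $(m,w)$ to the two quadrilateral children $Q_1$ and $Q_2$.

Furthermore, $(y_1,y_2,y_3)$ is a frame of the left triangular child. The correct arcs are selected because the differences $y_k-iy_{k+1}$ are $v,w,-m$, which lie over the axis. Thus Lemma \ref{lem:tri} applies to all triangles.

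Define complex parameters $p,q$ of $Q$, and real parameters $p^\pm,q^\pm$, by
\begin{gather*}
W_{[w]}-W_{[v]}=pv+qw,\\
p=(1-i)p^++(1+i)p^-,\qquad q=(1-i)q^++(1+i)q^-.
\end{gather*}
Mirroring replaces $(p,q)$ by $(-i\bar p,-i\bar q)$, that is, it changes the signs of $p^-$ and $q^-$. Let $\gamma\in(1.71,1.72)$ be a root of $2\gamma^3-\gamma^2-3\gamma-2$, and put
\begin{equation*}
\lambda_1=\frac{\gamma^2}{\gamma^2+\gamma+1}<0.522,\qquad\lambda_2=\frac1{\gamma^2+\gamma+1}<0.178.
\end{equation*}

\begin{lem}\label{lem:quad}
For every quadrilateral, $p^+=\gamma q^+$ and $q^-=\gamma p^-$. The parameters of its children $Q_1,Q_2$ satisfy
\begin{equation*}
q_1^+=\lambda_1q^+,\quad q_2^+=\lambda_2q^+,\qquad p_1^-=\lambda_2p^-,\quad p_2^-=\lambda_1p^-.
\end{equation*}
\end{lem}

\begin{proof}
The increments of $W$ along the two left sides of $Q$ are the components of $pv+qw$ in $\Pi\oplus\Pi'$, namely
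\begin{equation}\label{eq:comp}
(\Re p-\Im q)\,v-\Im p\,(w-iv),\qquad(\Re q+\Im p)\,w+\Im q\,(v+iw).
\end{equation}
Their first coordinates have imaginary parts $v'\Im p$ and $w'\Im q$, and $v',w'$ are positive integers. Hence $\Im p$ and $\Im q$ are bounded uniformly in $Q$. By mirroring, so are $\Re p$ and $\Re q$.

Adding the increments across $Q_1$ and $Q_2$ gives
\begin{equation}\label{eq:sum}
p=p_1+\sigma,\qquad q=q_2+\sigma,\qquad\text{where }\sigma=q_1+p_2.
\end{equation}
Let $a,b$ be the parameters of the left triangular child. The increment $a(m-iv)+b(w-iv)$ along its first side is the difference of the first vectors in \eqref{eq:comp} for $Q$ and for $Q_1$. Comparing coefficients,
\begin{equation}\label{eq:ab}
a+b=-\Im\sigma,\qquad a=\Re\sigma+\Im(p_1-p_2-q_2).
\end{equation}
Thus the relation $a=b$ reads $2\Re\sigma+\Im(2p_1+q_1-p_2-2q_2)=0$. Together with its mirror image, this gives
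\begin{equation}\label{eq:quadrec}
2p_1^+=q_1^++3p_2^++2q_2^+,\qquad2q_2^-=p_2^-+3q_1^-+2p_1^-.
\end{equation}
The two equations are exchanged by swapping $p$ with $q$ and $1$ with $2$, which preserves \eqref{eq:sum}. So it is enough to treat the first, and we drop the superscript.

By \eqref{eq:sum} and the equation for $\gamma$,
\begin{equation*}
(p-\gamma q)-\lambda_2(p_1-\gamma q_1)-\lambda_1(p_2-\gamma q_2)=\frac{2p_1-q_1-3p_2-2q_2}{2\gamma-1}=0.
\end{equation*}
The supremum of $\abs{p-\gamma q}$ over all quadrilaterals is finite, and by this identity it is at most $\lambda_1+\lambda_2<1$ times itself. So it vanishes. Now \eqref{eq:quadrec} becomes $(2\gamma-1)q_1=(3\gamma+2)q_2$, that is, $q_1=\gamma^2q_2$. Finally $q=q_1+(\gamma+1)q_2$, and the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}

Define the size of a quadrilateral by $\norm Q=(\abs p+\abs q)(v'+w')$. In $\ell$ generations, $v'+w'$ grows at most by a factor $K\varphi^\ell$, where $\varphi$ is the golden ratio. We have $\varphi\lambda_1<0.85$, $\varphi\lambda_2<0.3$ and $0.85^{3/2}+0.3^{3/2}<0.95$. By Lemma \ref{lem:quad}, the quadrilaterals $Q'$ which lie $\ell$ generations below $Q$ therefore satisfy
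\begin{equation}\label{eq:quadsize}
\norm{Q'}\le K\,0.85^\ell\norm Q,\qquad\sum_{Q'}\norm{Q'}^{3/2}\le K\,0.95^\ell\norm Q^{3/2}.
\end{equation}
By \eqref{eq:ab} and \eqref{eq:curv}, the triangular children of $Q$ have size at most $K\norm Q$. By \eqref{eq:side} and \eqref{eq:comp}, the values of $Z$ at the corners of a gap differ by at most $K$ times its size.

Every child shares a corner with its parent. Summing a geometric series, we see that the oscillation of $Z$ over all contacts in a gap is at most $K$ times its size. This tends to $0$ uniformly with the depth. As gaps of equal depth meet only in corners, $Z$ extends to a continuous function on the gasket.

We next identify $z$ with $Z$. Fix a circle and write $Z(\theta)$ for the value at $c+r\e^{i\theta}$. The identity $h(\theta)=\Im(Z(\theta)\e^{i\theta/2})$ holds at contacts, hence everywhere. Let $\theta$ be a point of differentiability of $h$ which is not a contact. It lies in sides $[\theta_1,\theta_2]$ of triangles $T$ of arbitrarily large depth. By \eqref{eq:side}, $Z(\theta_2)-Z(\theta_1)$ is a combination of $\e^{-i\theta_1/2}$ and $\e^{-i\theta_2/2}$ with real coefficients of modulus at most $\norm T$. Hence
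\begin{equation*}
h(\theta_2)-h(\theta_1)=\Im\big(Z(\theta_1)(\e^{i\theta_2/2}-\e^{i\theta_1/2})\big)+O\big(\norm T(\theta_2-\theta_1)\big).
\end{equation*}
In the limit we get $2h'(\theta)=\Re(Z(\theta)\e^{i\theta/2})$. Thus $h\in C^1$, and by \eqref{eq:zh}, $z(c+\rho\e^{i\theta})=Z(\theta)$ almost everywhere. Since the gasket is a null set, we may redefine $z(\zeta)$ as the value of $Z$ at the point of $\A$ nearest to $\zeta$. This proves (a), and (b) follows from \eqref{eq:Gh}.

For (c), note that \eqref{eq:trisize} and H\"older's inequality give
\begin{equation*}
\sum_k\norm{T_k}^{1.9}\le3^{0.05}\Big(\frac{5+2\sqrt3}9\Big)^{0.95}\norm T^{1.9}\le0.997\,\norm T^{1.9}.
\end{equation*}
So $z(\A\cap T)$ has dimension at most $1.9$ for each of the countably many triangles. The remaining points of the gasket lie in quadrilaterals of every depth, and by \eqref{eq:quadsize} their image has dimension at most $3/2$. \qed

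\section{The Patches}\label{sec:patches}

We now go back from the variable $\zeta$ to the variable $x$.

\begin{lem}\label{lem:alt}
In the situation of Lemma \ref{lem:branch}, assume $\abs{\zeta^*}>R+12$. Then either $f(x)=A_C(x)$ for a circle $C$ whose closed disc contains $\zeta^*$, or $\zeta^*$ is not a centre and $x=z(\zeta^*)$.
\end{lem}

\begin{proof}
Suppose that both alternatives fail. Since $f(x)=G(\zeta^*,x)$, the point $\zeta^*$ is not a centre, and $e=x-z(\zeta^*)\ne0$. Put $\omega=\bar e/e$. If $\zeta^*=c+\rho\e^{i\theta}$ lies in a closed disc, then $e\notin\R\e^{-i\theta/2}$ by Proposition \ref{prop:lin}(b). This means that $\omega\neq\e^{i\theta}$, or
\begin{equation}\label{eq:nondeg}
1-\Re(\omega\e^{-i\theta})>0.
\end{equation}
By \eqref{eq:lin} and the continuity of $z$ at $\zeta^*$,
\begin{equation}\label{eq:exp}
G(\zeta^*+\xi,x)-f(x)=e\Lambda(\xi)+o(\abs\xi),
\end{equation}
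where $\Lambda(\xi)=\xi+\omega\big(H(\zeta^*+\xi)-H(\zeta^*)\big)$. We claim that, for some $\delta>0$ and a sequence of radii $t\downarrow0$, we have $\abs{\Lambda(\pm t\omega)}\ge\delta t$.

\textbf{Case 1.} The point $\zeta^*$ lies in an open disc. Then the derivative of $t\mapsto\Lambda(t\omega)/\omega$ at $0$ is the positive number \eqref{eq:nondeg}.

\textbf{Case 2.} The point $\zeta^*$ lies in $\A$. Then $H(\zeta^*)=0$, so $\Lambda(t\omega)/\omega\ge t$ for $t>0$. If $\zeta^*-t\omega\in\A$ for arbitrarily small $t>0$, then $\abs{\Lambda(-t\omega)}=t$ for these $t$. Otherwise the points $\zeta^*-t\omega$, for small $t>0$, lie in a single open disc with $\zeta^*$ on its boundary. The left derivative of $\Lambda(t\omega)/\omega$ at $0$ is then again \eqref{eq:nondeg}.

This proves the claim. Let $\abs\xi=t$ be one of these radii. As $\Im(\Lambda(\xi)/\omega)=\Im(\xi/\omega)$, the point $\xi$ is within $\sqrt2\abs{\Lambda(\xi)}$ of one of $\pm t\omega$. Since $\Lambda$ is $2$-Lipschitz, it follows that $\abs{\Lambda(\xi)}\ge\delta t/4$. Moreover $\abs{\Lambda(\xi)-\xi}\le\abs\xi$, so $\Lambda$ has winding number $1$ along the circle. For small $t$ the same is true of \eqref{eq:exp}, which contradicts Lemma \ref{lem:branch}.
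\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E=\{0\}\cup z(\A\cap X')$. By Proposition \ref{prop:lin} and \eqref{eq:asym}, this set is compact and has dimension at most $1.9$. Using \eqref{eq:hess}, choose $r_1<\min(r_0/4,1/2)$ such that $\abs{\zeta_j(x)}>R+13$ for all $j$ and $0<\abs x<r_1$.

Let $\abs x<r_1$ and $x\notin E$. The points $\eta_j(x)$ have a limit point $\zeta^*$ in $X$, and $z_j$ maps them to $x$. Unless $\zeta^*$ is a centre, $z(\zeta^*)\in E$ by Proposition \ref{prop:lin}(a). So Lemma \ref{lem:alt} shows that $f(x)=A_C(x)$ for some lifted circle $C$.

A component $P$ is thus covered by the relatively closed sets $\{f=A\}$, where $A$ runs through a countable family of affine maps. By \eqref{eq:inv}, two distinct maps of this family agree in at most one point. Remove all such points from $P$. The complement of a countable set in a plane domain is path connected. By Sierpi\'nski's theorem, an interval cannot be partitioned into countably many closed sets of which at least two are non-empty. Hence $f$ equals a single map $A_C$ on the remaining set, and by continuity on $P$.

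Therefore $\partial f=c$ and $\db f=r$ on $P$, which says that $D^2u=M_C$ and $s=2+r$. Finally $\partial f_j\to\partial f$ as distributions, so \eqref{eq:hess} gives the bound on $c$.
\end{proof}

\subsection{Every Circle Occurs}

\begin{lem}\label{lem:open}
Let $C$ be a lifted circle with $\abs c$ sufficiently large. If $z$ is not constant on $C$, then there is a patch with circle $C$.
\end{lem}

\begin{proof}
Let $\zeta\in\A$, with $\abs\zeta>R+12$, lie on no circle. By Lemma \ref{lem:alt}, every limit point of $z_j(\zeta)$ equals $z(\zeta)$. Hence $f(z(\zeta))=G(\zeta,z(\zeta))$. Such points are dense in the gasket, so this identity extends to $C$. By Proposition \ref{prop:lin}(b), $f=A_C$ on the closed curve $z(C)$.

This curve is rectifiable. Indeed, by Lemma \ref{lem:tri}, all increments of $Z$ along a side of a triangle $T$ are non-negative combinations of $ad_k$ and $a\,id_{k+1}$. So the image of the side has length at most $2\norm T$. A side of a quadrilateral consists, up to an endpoint, of one side of a triangle from each later generation, and \eqref{eq:quadsize} applies. Using $Z=(2h'+ih)\e^{-i\theta/2}$ and integrating by parts, we find that the signed area enclosed by the curve is
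\begin{equation*}
\frac12\oint\Im(\bar Z\,dZ)=\int_0^{2\pi}\Big(h'^2-\frac{h^2}4\Big)d\theta.
\end{equation*}
Since $h(\theta+2\pi)=-h(\theta)$, Fourier expansion shows that this is positive unless $h$ is a combination of $\e^{\pm i\theta/2}$, in which case $Z$ is constant. Hence the complement of the curve has a bounded component $U$. By \eqref{eq:asym}, $\overline U\subset\{0<\abs x<r_1\}$.

Let $g$ be a real quadratic polynomial with $4\partial(g-\frac12\abs x^2)=A_C$. The gradient of $u-g$ vanishes on the rectifiable curve $z(C)$, so we may assume that $u=g$ on it. Both functions solve the sandpile equation in $U$. Hence $u=g$ in $U$, and every patch meeting $U$ has circle $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Choose a triangle $T$ with a side on $C$. By Lemmas \ref{lem:tri} and \ref{lem:quad} and by \eqref{eq:ab}, the number $a(T)$ is a linear function of the parameters $(q^+,p^-)\in\R^2$ of the gap of depth $0$ containing $T$. This function is the same for all translates of $T$. It is not zero, because $q_1^++p_2^+=(\lambda_1+\gamma\lambda_2)q^+$.

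Suppose that $a$ vanishes on all lifted translates of $T$ with $\abs\zeta$ large. Then the parameters of all distant gaps of depth $0$ lie on one line through the origin. So the increments $Z_{t+2i}-Z_t=p+q$, for large $t\in2\Z[i]$, lie in a fixed real line through $0$. By \eqref{eq:asym}, $Z$ tends to $0$ along vertical rays. Summing the increments, we find that $Z_t$ lies in this line for all large $t\in2\Z[i]$ with $\Im t>0$. This is impossible, since $\pi tZ_t^2\to1$.

Hence $z$ is non-constant on lifted translates of $C$ with arbitrarily large centres. Lemma \ref{lem:open} provides the patches, and by the bound on $c$ in Theorem \ref{thm:main} they tend to the origin.
\end{proof}

\subsection{Patterns on the Lattice}

\begin{proof}[Proof of Theorem \ref{thm:pattern}]
By the least action principle \cite{FLP}, $u_n$ is the least non-negative integer function with $n\delta_0+\Delta u_n\le3$. It is therefore recurrent on $\{u_n>0\}\setminus\{0\}$. Indeed, suppose that $\Delta g'\le3$ on a finite subset $Y$, and that the maximum $m$ of $u_n-g'$ over $Y$ exceeds its values on the outer boundary of $Y$. Replacing $u_n$ by $\min(u_n,g'+m-1)$ on $Y$ would give a smaller function of the same kind.

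Let $\varepsilon>0$. Since $E$ is a null set, there are finitely many disjoint closed discs, each inside a patch, which cover all but a proportion $\varepsilon$ of $\{\abs x<r_1\}$. Take one of them, with circle $C$, and dilate it by $\sqrt n$. By Theorems \ref{thm:PS} and \ref{thm:main}, on the dilated disc $u_n$ is positive for large $n$, and it differs from $o_C$ by an affine function plus $o(n)$. Rounding the coefficients of this affine function to integers costs $O(\sqrt n)$. Subtracting it changes neither recurrence nor the Laplacian $\Delta u_n=s_n$. By Theorem \ref{thm:stab}, the proportion of good vertices in the dilated disc tends to $1$. As $\varepsilon$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
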